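\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}
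\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Optimal eigenvalues under curvature bounds]{Eigenvalue optimisation under curvature bounds and Weyl's law on collapsing manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We maximise the $k$th Laplace eigenvalue amongst $d$-dimensional spaces of unit volume and nonnegative Ricci curvature, understood in the synthetic sense. In every dimension the maximum is asymptotic to $C_dk^{2/d}$, where $C_d$ exceeds the Weyl constant and solves a variational problem in dimension $d-1$. Maximisers collapse to threads of length comparable to $k^{1-1/d}$, whose cross-sections optimise that problem. We find $C_2=2\pi^2$ and $C_3=4\pi^2/3^{1/3}$, the optimal cross-sections being a circle and an equilateral torus. These are the sharp leading constants in the inequalities of Buser and Li--Yau for smooth surfaces and three-manifolds. For hyperbolic surfaces we obtain two-term asymptotics for the maximum, uniformly in the genus, and we show that in fixed genus maximisers pinch an entire pants decomposition at an explicit rate.
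\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with Laplace eigenvalues
\[
0=\lambda_0(M)<\lambda_1(M)\le\lambda_2(M)\le\dotso
\]
and counting function $N(\lambda;M)=\#\{k:\lambda_k(M)<\lambda\}$. By Weyl's law, the scale invariant quantities $\Lambda_k(M)=\Vol(M)^{2/d}\lambda_k(M)$ satisfy
\[
\Lambda_k(M)\sim W_d\,k^{2/d},\qquad W_d=4\pi^2\omega_d^{-2/d},
\]
where $\omega_d$ is the volume of the unit ball of $\R^d$.

\subsection{Asymptotic eigenvalue optimisation}

Given a class $\CG$ of spaces, put
\begin{equation}\label{eq:problem}
\Lambda_k^\star(\CG)=\sup_{M\in\CG}\Lambda_k(M).
\end{equation}
We call a sequence $M_k\in\CG$ \emph{asymptotically maximising} if $\Lambda_k(M_k)/\Lambda_k^\star(\CG)\to1$. One would like to know how fast $\Lambda_k^\star(\CG)$ grows, and what such sequences look like.

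Antunes and Freitas \cite{AF} and Gittins and Larson \cite{GL} showed that optimal rectangles and cuboids become regular as $k\to\infty$. Lagac\'e \cite{Lagace} found the opposite behaviour for flat tori: when $d\le10$, maximisers of unit volume have injectivity radius $O(k^{-1/d})$. Explicit candidates for the optimal flat tori were given by Kao, Lai and Osting \cite{KLO} for $d=2$, and by Kao, Osting and Turner \cite{KOT} for $d\le8$. All these results rest on an explicit description of the spectrum by lattice points.

Here we allow curved metrics. Some constraint is needed, since for $d\ge3$ the supremum over all metrics is infinite \cite{CD}. A classical constraint making it finite is $\Ric\ge0$, and we denote by $\CM_d$ the class of closed connected $d$-manifolds satisfying it. Limits of such manifolds can be singular, so we also use the larger class $\CR_d$ of compact noncollapsed $\RCD(0,d)$ spaces, recalled in Section \ref{sec:facts}.

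For $X\in\CR_{d-1}$, set
\begin{equation}\label{eq:rho}
\rho(X)=\frac{1}{\pi\Vol(X)}\sum_{n\ge0}\bigl(1-\lambda_n(X)\bigr)_+^{1/2}.
\end{equation}
This is the number of states below energy $1$, per unit volume, on the cylinder $\R\times X$. Define
\[
\sigma_d=\inf_{X\in\CR_{d-1}}\rho(X),\qquad C_d=\sigma_d^{-2/d}.
\]
When $\rho(X)=\sigma_d$ we say that $X$ is an \emph{optimal cross-section}, and that $\R\times X$ is an \emph{optimal cylinder}.

\begin{thm}\label{thm:value}
Let $d\ge2$. The supremum $\Lambda_k^\star(\CR_d)$ is attained for each $k\ge1$, and optimal cross-sections exist. Moreover $W_d<C_d<\infty$, and
\[
\lim_{k\to\infty}k^{-2/d}\Lambda_k^\star(\CR_d)=C_d .
\]
\end{thm}

The next theorem says that maximisers shrink to the size of a wavelength in exactly $d-1$ directions.

\begin{thm}\label{thm:shape}
Let $d\ge2$ and let $M_k$ be asymptotically maximising in $\CR_d$.
\begin{enumerate}
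\item Normalise by $\lambda_k(M_k)=1$, and choose $x\in M_k$ uniformly at random. The pointed Gromov--Hausdorff distance from $(M_k,x)$ to the set of pointed optimal cylinders tends to $0$ in probability.
\item If we normalise instead by $\Vol(M_k)=1$, then $\diam(M_k)\asymp k^{1-1/d}$.
\end{enumerate}
\end{thm}

In dimensions two and three we can identify the optimal cross-section.

\begin{thm}\label{thm:low}
For $d=2$ the only optimal cross-section is the circle of length $2\pi$. For $d=3$ it is the flat equilateral torus with $\lambda_1=1$. Hence
\[
C_2=2\pi^2,\qquad C_3=\frac{4\pi^2}{3^{1/3}}.
\]
In both dimensions $\Lambda_k^\star(\CM_d)\sim C_dk^{2/d}$, and Theorem \ref{thm:shape} holds for asymptotically maximising sequences in $\CM_d$.
\end{thm}

For comparison, $W_2=4\pi$ and $W_3=(6\pi^2)^{2/3}$. The values $C_2$ and $C_3$ are reached by the flat tori of \cite{KLO,KOT}. The content of Theorem \ref{thm:low} is that no metric of nonnegative Ricci curvature does better to leading order.

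We also extend the upper bound of \cite{Lagace} on the injectivity radius to curved classes in every dimension.

\begin{cor}\label{cor:inj}
Let $d\ge2$ and let $\CG\subset\CM_d$ contain the flat tori. If $M_k$ is asymptotically maximising in $\CG$ and is rescaled to unit volume, then $\inj(M_k)\ll k^{-1/d}$.
\end{cor}

\begin{rem}
For $d\ge4$ we do not determine $C_d$, nor whether smooth manifolds achieve it. The answer for $d=4$ does not come from the densest lattice packing of $\R^3$. Indeed, if $\lambda_1(X)=1$ then $\rho(X)=1/(\pi\Vol(X))$. With this normalisation the torus dual to the face-centred cubic lattice has volume $\sqrt2(2\pi)^3\approx350.8$, whereas the Poincar\'e homology sphere has volume $168^{3/2}\pi^2/60\approx358.2$.
\end{rem}

The other natural successors of flat tori are closed oriented hyperbolic surfaces of genus $g\ge2$. Their area is fixed by the genus, and the gain from degeneration appears in the second term. Let
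\[
\Cl(x)=\sum_{n\ge1}\frac{\sin nx}{n^2},\qquad \phi(x)=\frac{\Cl(x)}{x}\quad(x>0).
\]
The function $\phi$ attains its minimum $-\beta$ at a single point $x_\star$. Numerically, $\beta\approx0.1986$ and $x_\star\approx4.97$.

\begin{thm}\label{thm:hyp}
There is an absolute constant $C$ with the following property. Let $g\ge2$ and $s=\sqrt{k/(g-1)}\ge C$. Then $\lambda_k$ attains a maximum amongst hyperbolic surfaces $S$ of genus $g$, and
\[
\max_S\lambda_k(S)=s^2+\frac{6\beta}{\pi}\,s+O\Bigl(\frac{s}{\log s}\Bigr).
\]
If also $\log s\ge Cg$, then every maximiser has a pants decomposition all of whose $3g-3$ curves have length
\[
\frac1s\Bigl(x_\star+O\bigl(\sqrt{g/\log s}\,\bigr)\Bigr).
\]
The implicit constants are absolute.
\end{thm}

\subsection{Uniform versions of Weyl's law}

Weyl's law holds on each compact noncollapsed $\RCD$ space \cite{AHT,ZZ}, but it is not uniform in the space. Its uniform substitute goes back to Buser \cite{Buser79} and Li and Yau \cite{LY}; see also \cite{CM,HKP}. It states that if $\Ric\ge-\kappa$, with $\kappa\ge0$, then
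\[
\lambda_k(M)\le A_d\Bigl(\frac{k}{\Vol(M)}\Bigr)^{2/d}+B_d\,\kappa .
\]
The usual proofs use test functions with disjoint supports, and do not give the best leading constant. We prove the following.

\begin{thm}\label{thm:buser}
For $d\ge2$ and $\eps>0$ there is $B=B(d,\eps)$ such that, for all $\kappa\ge0$, all $k\ge1$ and all compact noncollapsed $\RCD(-\kappa,d)$ spaces $M$,
\[
\lambda_k(M)\le(1+\eps)\,C_d\Bigl(\frac{k+B}{\Vol(M)}\Bigr)^{2/d}+B\kappa .
\]
In particular this holds for closed manifolds with $\Ric\ge-\kappa$. The constant $C_d$ cannot be lowered. For $d=2,3$ it cannot be lowered even for flat tori.
\end{thm}

Nothing is assumed here about the diameter, the injectivity radius or the topology.

\subsection{Plan of the paper and sketch of the proofs}

Section \ref{sec:facts} collects the results on lower Ricci bounds that we use.

In Section \ref{sec:cross} we study the model spaces $\R^j\times X$ with $X$ compact. Poisson summation shows that for $j\ge2$, rolling up one Euclidean direction into a suitable circle strictly lowers the density of states. We then find the optimal cross-sections of dimension one and two.

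In Section \ref{sec:limits} we look at a space from a random point, at the scale of the wavelength. The law of what we see is unchanged when the point follows Brownian motion. This stationarity and the splitting theorem force almost every limit to be a model space.

Section \ref{sec:max} deduces the results on Ricci curvature. Section \ref{sec:hyp} treats hyperbolic surfaces with the Selberg trace formula, keeping the contribution of short geodesics as a main term.

Two ideas are borrowed from other settings. Limits seen from a random point are Benjamini--Schramm limits, developed for manifolds in \cite{AB}. Riesz means of a cross-section appear as limits of collapsing convex domains in the work of Frank and Larson \cite{FL}.

\section{Some facts about lower Ricci curvature bounds}\label{sec:facts}

A metric space $Y$ is a \emph{noncollapsed} $\RCD(-\kappa,n)$ \emph{space} if, equipped with its $n$-dimensional Hausdorff measure $\Vol$, it satisfies the Riemannian curvature-dimension condition $\RCD(-\kappa,n)$; see \cite{DPG}. Examples are complete $n$-manifolds with $\Ric\ge-\kappa$ and their noncollapsed limits. These spaces are proper and geodesic, and they satisfy the Bishop and Bishop--Gromov inequalities. The compact ones have discrete spectrum. By convention, $\CR_0$ consists of a point of volume one.

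Let $\CY$ be the set of isometry classes of pointed noncollapsed $\RCD(-1,d)$ spaces, with the pointed Gromov--Hausdorff topology. Write $v(Y,y)=\Vol B(y,1)$.

\smallskip\noindent\textbf{(F1) Compactness} \cite{GMS,DPG}. Pointed $\RCD(-\kappa,d)$ spaces, with measure normalised on the unit ball, form a compact set for measured convergence. On $\CY$ the function $v$ is continuous, the sets $\{v\ge a\}$ with $a>0$ are compact, and convergence implies convergence of the volume measures. If the limit is compact, each eigenvalue converges.

\smallskip\noindent\textbf{(F2) Splitting and products} \cite{Gigli,DPG,AGS}. An $\RCD(0,n)$ space containing a line splits along that line as $\R\times X$. The product $\R\times X$ is a noncollapsed $\RCD(0,n)$ space if and only if $X$ is a noncollapsed $\RCD(0,n-1)$ space. In that case $S_L\times X$ is also a noncollapsed $\RCD(0,n)$ space, where $S_L$ is the circle of length $L$. The heat kernel of a product is the product of the heat kernels.

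\smallskip\noindent\textbf{(F3) Heat kernels} \cite{JLZ}, \cite[Theorem 3.3]{AHT}. The heat kernel of an $\RCD(-\kappa,n)$ space is continuous and symmetric, and has total mass one. For $\kappa t\le1$, with $C$ depending only on $n$,
\[
p_t(y,y)\ge\frac{C^{-1}}{\Vol B(y,\sqrt t)},\qquad
p_t(y,z)\le\frac{C\,e^{-\dist(y,z)^2/5t}}{\Vol B(y,\sqrt t)}.
\]
Along a convergent sequence of spaces, $p_t(y_i,z_i)\to p_t(y,z)$ whenever $y_i\to y$ and $z_i\to z$.

\smallskip\noindent\textbf{(F4) Measure contraction} \cite{Rajala}. Let $p$ be a point and $B$ a ball in an $\RCD(0,n)$ space. There is a random constant speed minimising geodesic $c:[0,1]\to Y$ from $p$ to a point of $B$ such that, for $0<t\le1$ and every Borel set $E$,
\[
\mathbb P\bigl(c(t)\in E\bigr)\le t^{-n}\Vol(E)/\Vol(B).
\]

\smallskip
We record one consequence of the Bishop--Gromov inequality when $\kappa=0$. If $\dist(p,y)=s\ge2$, then $B(y,1)\subset B(p,s+1)\setminus B(p,s-1)$, so that
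\begin{equation}\label{eq:linear}
\Vol B(y,1)\le\frac{2n}{s}\Vol B(p,s+1).
\end{equation}
In particular, noncompact $\RCD(0,n)$ spaces have infinite volume.

\section{Optimal cross-sections}\label{sec:cross}

For $1\le j\le d$ and $X\in\CR_{d-j}$, put
\[
\rho_j(X)=\frac{\omega_j}{(2\pi)^j\Vol(X)}\sum_{n\ge0}\bigl(1-\lambda_n(X)\bigr)_+^{j/2}.
\]
Thus $\rho_1=\rho$, while $\rho_d(\mathrm{point})=W_d^{-d/2}$.

\subsection{Rolling up a Euclidean direction}

\begin{lem}\label{lem:roll}
Let $j\ge2$ and $X\in\CR_{d-j}$. There is $L>0$ such that $\rho_{j-1}(S_L\times X)<\rho_j(X)$. Consequently $\rho_j(X)>\sigma_d$, and some flat torus $X'$ of dimension $d-1$ has $\rho(X')<W_d^{-d/2}$.
\end{lem}

\begin{proof}
Let $a_n=(1-\lambda_n(X))^{1/2}$ for the finitely many $n$ with $\lambda_n(X)<1$. Set
\[
G(\xi)=\frac{\omega_{j-1}}{(2\pi)^{j-1}\Vol(X)}\sum_n(a_n^2-\xi^2)_+^{(j-1)/2},\qquad
\widehat G(u)=\frac1{2\pi}\int_\R G(\xi)e^{-iu\xi}\de\xi .
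\]
Then $\widehat G(0)=\rho_j(X)$. For $u>0$, $\widehat G(u)$ is a positive combination of the functions $u^{-j/2}J_{j/2}(a_nu)$. Hence, as $u\to\infty$,
\[
\widehat G(u)=u^{-(j+1)/2}\Bigl(\sum_nc_n\cos(a_nu-\vartheta)+O(u^{-1})\Bigr),
\]
with $c_n>0$ and $\vartheta=(j+1)\pi/4$. Since $j\ge2$, the Poisson summation formula converges absolutely and gives
\[
\rho_{j-1}(S_L\times X)=\frac1L\sum_{m\in\Z}G\Bigl(\frac{2\pi m}{L}\Bigr)
=\rho_j(X)+2L^{-(j+1)/2}\bigl(\Theta(L)+O(L^{-1})\bigr),
\]
where
\[
\Theta(L)=\sum_{l\ge1}\sum_nc_n\,l^{-(j+1)/2}\cos(la_nL-\vartheta).
\]
The function $\Theta$ is uniformly almost periodic and has mean zero. It is not identically zero, because terms with the same frequency have the same phase and positive amplitudes. Therefore $\liminf_{L\to\infty}\Theta(L)<0$, which proves the first claim. The other two follow by iteration.
\end{proof}

\subsection{Cross-sections of dimension one and two}

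Write $A_\star=8\pi^2/\sqrt3$.

\begin{lem}\label{lem:surf}
A closed Alexandrov surface of nonnegative curvature and area $A$ satisfies
\[
\lambda_1A\le A_\star,\qquad\lambda_2A\le20\pi,\qquad\lambda_nA\le8\pi(n+1)\quad(n\ge1).
\]
Equality holds in the first inequality only for flat equilateral tori.
\end{lem}

\begin{proof}
By the Gauss--Bonnet theorem, the surface is a sphere, a projective plane, a flat torus or a flat Klein bottle.

Every smooth metric on the sphere has $\lambda_nA\le8\pi n$ \cite{KNPP}. Every smooth metric on the projective plane has $\lambda_nA\le4\pi(2n+1)$ \cite{Karpukhin}. A closed Alexandrov surface is a limit of smooth metrics on the same surface with a uniform lower curvature bound; see for instance \cite{Richard}. By (F1) both inequalities pass to the limit. As $12\pi<A_\star$, this settles the first two cases.

On a flat torus $\lambda_1=\lambda_2$. The densest lattice packing of the plane gives $\lambda_1A\le A_\star<20\pi$, with the stated equality case. By van der Corput's theorem \cite[Chapter III]{Cassels}, a closed centred disc of area $4m/A$ contains at least $m$ pairs of nonzero points of the dual lattice. Hence $\lambda_{2m}A\le16\pi m$, which gives the third inequality.

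A flat Klein bottle is doubly covered by a rectangular torus with sides $a,b$, where $ab=2A$. Its eigenvalues are $4\pi^2(p^2/a^2+q^2/b^2)$, with $p\in\Z$, $q\ge0$, and $p$ even if $q=0$. Put $t=b/a$. Using the pairs $(0,1)$, $(0,2)$, $(\pm1,1)$ and $(\pm2,0)$, we get
\[
\lambda_1A\le2\pi^2\min(4t,t^{-1})\le4\pi^2<A_\star,\qquad
\lambda_2A\le2\pi^2\min(4t,\,t+t^{-1},\,4t^{-1})\le A_\star .
\]
The same list of eigenvalues shows that if the covering torus has at least $2m+1$ eigenvalues in $[0,\lambda]$, then the Klein bottle has at least $m$. The bound for tori now gives $\lambda_{m-1}A\le8\pi m$.
\end{proof}

\begin{prop}\label{prop:low}
We have $\sigma_2=1/(2\pi^2)$ and $\sigma_3=1/(\pi A_\star)$. The optimal cross-sections are those named in Theorem \ref{thm:low}.
\end{prop}

\begin{proof}
An element of $\CR_1$ is a circle or an interval \cite{KL}. An element of $\CR_2$ is an Alexandrov surface of nonnegative curvature, possibly with boundary \cite{LS}.

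If $X$ has boundary, its double $DX$ is a closed space of the same kind \cite[Chapter 10]{BBI}. Neumann bracketing gives $\lambda_n(DX)\ge\lambda_n(X\sqcup X)$ for all $n$, and $\lambda_1(DX)>0=\lambda_1(X\sqcup X)$. Thus $\rho(X)>\rho(DX)$, and we may assume that $X$ is closed.

Let $X$ be the circle of length $2\pi r$. Then
\[
\sum_{m\in\Z}\bigl(1-m^2/r^2\bigr)_+^{1/2}\ge\sum_{m\in\Z}\bigl(1-|m|/r\bigr)_+\ge r .
\]
The last inequality is strict for $r<1$. For $r\ge1$ it holds because the middle sum equals $r$ at integers and is concave between them. The first inequality is strict for $r>1$. Hence $\rho(X)\ge1/(2\pi^2)$, with equality only for $r=1$.

Now let $X$ be a closed surface of area $A$. By Lemma \ref{lem:surf}, $\pi A\rho(X)\ge H(A)$, where
\[
H(A)=1+\Bigl(1-\frac{A_\star}A\Bigr)_+^{1/2}+\Bigl(1-\frac{20\pi}A\Bigr)_+^{1/2}+\sum_{i\ge4}\Bigl(1-\frac{8\pi i}A\Bigr)_+^{1/2}.
\]
We claim that $H(A)>A/A_\star$ for $A\ne A_\star$. This is clear for $A<A_\star$, and $H(A_\star)=1$. The function $H$ is continuous, and it is concave between consecutive terms of the sequence $A_\star,20\pi,32\pi,40\pi,48\pi,\dotsc$. It therefore suffices to check the claim at $20\pi$ and at $8\pi n$ for $n\ge4$.

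First, $H(20\pi)>1.52$ and $20\pi/A_\star<1.38$. Next, $8\pi n/A_\star=\sqrt3\,n/\pi<0.5514\,n$. Since $A_\star<16\pi$ and $20\pi<24\pi$,
\[
H(8\pi n)\ge1+\frac1{\sqrt n}\sum_{l=1}^{n-2}\sqrt l .
\]
The right-hand side exceeds $2.207$ for $n=4$ and $2.85$ for $n=5$, which is enough. For $n\ge6$, concavity bounds the sum below by $\int_{1/2}^{n-3/2}\sqrt x\de x$. Thus
\[
H(8\pi n)\ge\frac{2n}3-\frac12-\frac1{4\sqrt n}>0.5514\,n ,
\]
and the claim is proved.

It follows that $\rho(X)\ge1/(\pi A_\star)$, with equality exactly when $A=A_\star$ and $\lambda_1(X)\ge1$. By Lemma \ref{lem:surf} this singles out the equilateral torus.
\end{proof}

\section{Limits at the scale of the wavelength}\label{sec:limits}

For a compact noncollapsed $\RCD(-1,d)$ space $M$, let $\nu_M$ be the law on $\CY$ of $(M,x)$, with $x$ uniformly distributed. The following result replaces Weyl's law along a sequence which may collapse.

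\begin{thm}\label{thm:limit}
Let $M_i$ be compact noncollapsed $\RCD(-\kappa_i,d)$ spaces. Suppose that $\kappa_i\to0$, that $\Vol(M_i)\to\infty$, and that $N(1;M_i)/\Vol(M_i)$ is bounded. Then along a subsequence $\nu_{M_i}$ converges weakly to a probability measure $\nu$. This measure is concentrated on spaces $\R^j\times X$ with $1\le j\le d$ and $X\in\CR_{d-j}$. Along the same subsequence,
\begin{equation}\label{eq:limit}
\liminf_{i\to\infty}\frac{N(1;M_i)}{\Vol(M_i)}\ge\int\rho_j(X)\de\nu\ge\sigma_d .
\end{equation}
If the left-hand side equals $\sigma_d$, then $\nu$ is concentrated on optimal cylinders.
\end{thm}

\subsection{The local counting function}

Let $(Y,y)\in\CY$. By the spectral theorem, $t\mapsto p_t(y,y)$ is completely monotone. It is thus the Laplace transform of a measure $\mu_{Y,y}$ on $[0,\infty)$, and we put
\[
F(Y,y)=\mu_{Y,y}\bigl([0,1)\bigr).
\]
By (F3) and the continuity theorem for Laplace transforms, $F$ is lower semicontinuous on $\CY$. For compact $M$, the eigenfunction expansion gives
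\begin{equation}\label{eq:NF}
\frac{N(1;M)}{\Vol(M)}=\int F\de\nu_M .
\end{equation}
Collapse below the scale of the wavelength makes $F$ large.

\begin{lem}\label{lem:collapse}
There are $c,\kappa_0>0$, depending only on $d$, such that $F\ge c/v$ on every noncollapsed $\RCD(-\kappa_0,d)$ space.
\end{lem}

\begin{proof}
For $t\ge1$ we have $p_t(y,y)\le F(Y,y)+e^{-(t-1)}p_1(y,y)$. If $\kappa_0t\le1$, then (F3) and the Bishop--Gromov inequality give
\[
v(Y,y)F(Y,y)\ge c_1t^{-d/2}-c_2e^{-t},
\]
with $c_1,c_2>0$ depending only on $d$. Fix $t$ making the right-hand side positive, and take $\kappa_0=1/t$.
\end{proof}

\subsection{Stationary measures}

Define Markov operators on $\CY$ by
\[
P_t\psi(Y,y)=\int_Yp_t(y,z)\,\psi(Y,z)\de\Vol(z).
\]
They preserve bounded continuous functions. Indeed, suppose that $(Y_i,y_i)\to(Y,y)$. The volume measures converge by (F1). The integrands converge along every sequence $z_i\to z$ by (F3). The Gaussian bound makes the tails uniformly small.

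Call a probability measure $\nu$ on $\CY$ \emph{stationary} if $\nu P_t=\nu$ for all $t$. Each $\nu_M$ is stationary, by symmetry of the heat kernel. By the previous paragraph, so is any weak limit of such measures.

\begin{lem}\label{lem:stationary}
Let $\nu$ be a stationary probability measure concentrated on $\RCD(0,d)$ spaces. Then $\nu$-almost every space is $\R^j\times X$ with $X$ compact, for some $0\le j\le d$.
\end{lem}

\begin{proof}
Let $\CY_j\subset\CY$ be the closed set of $\RCD(0,d)$ spaces which split off a factor $\R^j$. Let $\CC$ be the set of products of a Euclidean space and a compact space. Bounding the diameter of the compact factor shows that $\CC$ is a countable union of closed sets. The sets
\[
\CN_j=\CY_j\setminus(\CY_{j+1}\cup\CC),\qquad0\le j<d,
\]
are therefore Borel, and membership in them does not depend on the base point. We must show that they are null.

Fix $j$ and a continuous function $\psi\ge0$ with compact support in $\CY\setminus\CY_{j+1}$. There is $L$ such that $\psi$ vanishes at $(\R^j\times X,(a,x))\in\CY_j$ whenever $x$ is the midpoint of a minimising geodesic of $X$ of length $2L$. Otherwise, by compactness, the support of $\psi$ would contain a space $\R^j\times X_\infty$ with a line in $X_\infty$. By (F2), that space would belong to $\CY_{j+1}$.

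Let $\R^j\times X$ belong to $\CN_j$, so that $X$ is noncompact. Let $E\subset X$ be the set of points which are not such midpoints. Fix $x\in X$ and $0<\delta<1$. If $c:[0,1]\to X$ is a minimising geodesic starting at $x$, then $c(1-\delta)$ can belong to $E$ only if it lies in $B(x,L/\delta)$. Applying (F4) to the ball $B(x,R)$ at time $1-\delta$ gives
\[
\Vol\bigl(E\cap B(x,R)\bigr)\le\bigl(1-(1-\delta)^{d-j}\bigr)\Vol B(x,R)+\Vol B(x,L/\delta).
\]
Since $X$ has infinite volume and $\delta$ is arbitrary, $E$ occupies a vanishing proportion of $B(x,R)$ as $R\to\infty$. The Gaussian bound and volume doubling then give $\int_Ep_t(x,\cdot)\to0$ as $t\to\infty$.

Thus $P_t\psi\to0$ pointwise on $\CN_j$. By stationarity and dominated convergence,
\[
\int_{\CN_j}\psi\de\nu=\int_{\CN_j}P_t\psi\de\nu\longrightarrow0 .
\]
The open set $\CY\setminus\CY_{j+1}$ is locally compact and $\sigma$-compact, so $\nu(\CN_j)=0$.
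\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

By \eqref{eq:NF} and Lemma \ref{lem:collapse}, the integrals $\int v^{-1}\de\nu_{M_i}$ are bounded for large $i$. By (F1) the measures $\nu_{M_i}$ are tight, so a subsequence converges to a stationary probability measure $\nu$. It is concentrated on $\RCD(0,d)$ spaces, because $\kappa_i\to0$. These spaces are almost surely noncompact, because Bishop's inequality forces $\diam(M_i)\to\infty$. Lemma \ref{lem:stationary} now gives the stated product form.

Let $u_n$ be orthonormal eigenfunctions of $X$. Separation of variables gives
\[
F\bigl(\R^j\times X,(a,x)\bigr)=\frac{\omega_j}{(2\pi)^j}\sum_n\bigl(1-\lambda_n(X)\bigr)_+^{j/2}u_n(x)^2 .
\]
As $X$ is compact and connected, $P_tF$ tends pointwise to the mean of this function over $X$, which is $\rho_j(X)$. Lower semicontinuity, stationarity and Fatou's lemma yield
\[
\liminf_{i\to\infty}\int F\de\nu_{M_i}\ge\int F\de\nu=\lim_{t\to\infty}\int P_tF\de\nu\ge\int\rho_j(X)\de\nu .
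\]
By Lemma \ref{lem:roll}, the last integrand is at least $\sigma_d$, with equality only if $j=1$ and $X$ is optimal. \qed

\section{From cross-sections to maximisers}\label{sec:max}

If $\lambda_k(M)=1$, then
\begin{equation}\label{eq:normal}
N(1;M)\le k\qquad\text{and}\qquad\Vol(M)=\Lambda_k(M)^{d/2}.
\end{equation}
Our competitors are products. For fixed $X\in\CR_{d-1}$,
\begin{equation}\label{eq:product}
N(1;S_L\times X)=\rho(X)\Vol(S_L\times X)+O_X(1).
\end{equation}
Choose $L$ so that the volume is $k/\rho(X)$ minus a large constant. Then $N(1;S_L\times X)\le k$, so $\lambda_k\ge1$ and
\begin{equation}\label{eq:competitor}
\Lambda_k(S_L\times X)\ge\bigl(k/\rho(X)-O_X(1)\bigr)^{2/d}.
\end{equation}

\subsection{Existence}

Take $X_i\in\CR_{d-1}$ with $\rho(X_i)\to\sigma_d$. By \eqref{eq:product} we can choose $L_i$ so that the spaces $M_i=S_{L_i}\times X_i$ satisfy $\Vol(M_i)\to\infty$ and $N(1;M_i)/\Vol(M_i)\to\sigma_d$. The equality case of Theorem \ref{thm:limit} shows that an optimal cross-section $X$ exists. In particular $\sigma_d\ge1/(\pi\Vol(X))>0$.

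Now let $M\in\CR_d$ have $\lambda_k(M)=1$. If $\diam(M)\ge4$, then \eqref{eq:linear} gives $v\le4d\Vol(M)/\diam(M)$ at every point. Together with \eqref{eq:NF}, \eqref{eq:normal} and Lemma \ref{lem:collapse}, this gives the Cheng-type bound
\begin{equation}\label{eq:cheng}
\diam(M)\ll_dk .
\end{equation}
For fixed $k$, a maximising sequence normalised in this way has bounded diameter and volume bounded below. By (F1), a subsequence converges to a maximiser.

\subsection{Proof of Theorems \ref{thm:value}, \ref{thm:low} and \ref{thm:buser}}

Suppose that the inequality of Theorem \ref{thm:buser} fails for some $\eps$. Then for each integer $i$ there is a counterexample $M_i,k_i,\kappa_i$ with $B=i$. Rescale so that $\lambda_{k_i}(M_i)=1$. Then
\[
\kappa_i<\frac1i,\qquad\Vol(M_i)>(1+\eps)^{d/2}\,\frac{k_i+i}{\sigma_d},\qquad N(1;M_i)\le k_i .
\]
This contradicts \eqref{eq:limit}, so the inequality holds.

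Taking $\kappa=0$ gives $\limsup k^{-2/d}\Lambda_k^\star(\CR_d)\le C_d$. The matching lower bound is \eqref{eq:competitor} with $X$ optimal, and it shows that $C_d$ cannot be lowered. Lemma \ref{lem:roll} gives $C_d>W_d$.

For $d=2,3$, Proposition \ref{prop:low} identifies $X$ and $C_d$, and the competitors $S_L\times X$ are flat tori. Hence $\Lambda_k^\star(\CM_d)\sim\Lambda_k^\star(\CR_d)$. A sequence which is asymptotically maximising in $\CM_d$ is therefore asymptotically maximising in $\CR_d$. \qed

\subsection{Proof of Theorem \ref{thm:shape}}

Normalise by $\lambda_k(M_k)=1$. By \eqref{eq:normal} and Theorem \ref{thm:value}, we have $\Vol(M_k)\sim k/\sigma_d$ and $N(1;M_k)\le k$. By Theorem \ref{thm:limit}, every subsequence has a further subsequence along which $\nu_{M_k}$ converges to a measure $\nu$ concentrated on optimal cylinders. This proves the first assertion.

Write $D_k=\diam(M_k)$. The second assertion is equivalent to $D_k\asymp k$. In view of \eqref{eq:cheng}, it remains to prove that $\Vol(M_k)\ll D_k$. It is enough to find, inside any subsequence with $\nu_{M_k}\to\nu$, a further subsequence on which this holds. We do so by finding a narrow neck through which many long geodesics must pass.

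\emph{Step 1: a neck on a long geodesic.} Take two points at distance $D_k$. Apply (F4), with $t=1/2$, to the first point and the ball of radius $D_k/2$ about the second. It follows that midpoints of minimising geodesics of length at least $D_k/2$ fill a proportion at least $4^{-d}$ of $M_k$.

Choose a compact set $\CK$ of pointed optimal cylinders with $\nu(\CK)>1-4^{-d}$. For large $k$, each fixed neighbourhood of $\CK$ contains $(M_k,x)$ for some such midpoint $x$. Passing to a subsequence, we get unit speed minimising geodesics $\gamma_k:[-D_k/4,D_k/4]\to M_k$ such that, with $x_k=\gamma_k(0)$, the spaces $(M_k,x_k)$ converge to a cylinder $\R\times X$ and $\gamma_k$ converges to a line. Since $X$ is compact, that line is parallel to the factor $\R$.

Put $R=20\diam(X)$. For large $k$, the inclusion
\begin{equation}\label{eq:thin}
B(x_k,r)\subset\{y:\dist(y,\gamma_k)\le r/10\}
\end{equation}
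holds with $r=R$.

\emph{Step 2: propagation to larger scales.} We claim that there is $L=L(d)\ge2$ such that \eqref{eq:thin} for a radius $r\le D_k/(4L)$ implies \eqref{eq:thin} for $2r$. If not, rescale a sequence of counterexamples with $L\to\infty$ to $r=1$. By (F1) and (F2), a subsequence converges to a product $\R\times Z$, and the geodesics converge to $\R\times\{z\}$. No point of $Z$ has distance to $z$ in the interval $(1/10,1)$. Since $Z$ is connected, the whole product lies within $1/10$ of the line. This contradicts the failure of \eqref{eq:thin} at radius $2$.

Hence \eqref{eq:thin} holds for all the radii $R,2R,4R,\dotsc$ up to some $r_k\asymp D_k$ with $r_k\le D_k/4$. Note that $r_k\to\infty$.

\emph{Step 3: the neck separates.} Suppose that $s=\dist(x_k,y)$ lies in $[R,r_k)$. By Step 2, $y$ is within $s/5$ of some point $\gamma_k(t)$. Any such $t$ has $|t|\ge4s/5$. As $\gamma_k$ is minimising, all such $t$ have the same sign. This divides the shell $B(x_k,r_k)\setminus B(x_k,R)$ into two disjoint relatively closed sets.

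The point $p=\gamma_k(-r_k/8)$ lies in one of them, and the ball $B=B(\gamma_k(r_k/8),r_k/100)$ lies in the other. A minimising geodesic $c:[0,1]\to M_k$ from $p$ to $B$ stays in $B(x_k,r_k)$, so it must meet $B(x_k,R)$. It then spends a time at least $R/r_k$ in $B(x_k,2R)$. For large $k$, all of this time lies in $[1/3,1]$. Integrating (F4) over this interval and using Bishop's inequality, we obtain
\[
\frac R{r_k}\le3^d\,\frac{\Vol B(x_k,2R)}{\Vol(B)}\le\frac{\omega_d(6R)^d}{\Vol(B)} .
\]
Thus $\Vol(B)\ll r_k$. The radius of $B$ is comparable to $D_k$, so the Bishop--Gromov inequality gives $\Vol(M_k)\ll D_k$. \qed

\subsection{Proof of Corollary \ref{cor:inj}}

Normalise by $\lambda_k(M_k)=1$. Use the flat torus of Lemma \ref{lem:roll} in \eqref{eq:competitor}. This gives $\Vol(M_k)\gg k$ and
\[
\limsup_{k\to\infty}\frac{N(1;M_k)}{\Vol(M_k)}<W_d^{-d/2}.
\]
Suppose that $\inj(M_k)\to\infty$ along a subsequence. In any pointed limit, every point then lies on a line through the base point. For $\R^j\times X$ with $X$ compact, this forces $X$ to be a point. The measure $\nu$ of Theorem \ref{thm:limit} is therefore concentrated on $\R^d$, and \eqref{eq:limit} contradicts the last display. So $\inj(M_k)$ is bounded, and rescaling to unit volume finishes the proof. \qed

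\section{Hyperbolic surfaces}\label{sec:hyp}

Let $S$ be a closed oriented hyperbolic surface of genus $g$. Let $\CS$ be the set of its unoriented primitive closed geodesics of length at most $2\arsinh1$. We use three facts from \cite[Chapter 4, Lemma 6.6.4, Theorem 8.1.1]{BuserBook}.
\begin{itemize}
\item The elements of $\CS$ are simple and disjoint, so $\#\CS\le3g-3$.
\item Apart from their iterates, at most $(g-1)e^{u+6}$ oriented closed geodesics have length at most $u$.
\item There are $O(g)$ eigenvalues in $[0,1/4]$.
\end{itemize}
All implicit constants in this section are absolute.

\subsection{Weyl's law with short geodesics}

For a fixed surface, the remainder $O(T/\log T)$ below is due to B\'erard \cite{Berard}. The accumulation of eigenvalues at bounded energy under pinching is studied in \cite{JZ}, and estimates for typical surfaces of large genus are in \cite{Monk}. We need to allow lengths comparable to the wavelength, so we follow the standard trace formula argument while keeping track of the short geodesics.

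\begin{lem}\label{lem:selberg}
For $T\ge3$,
\[
N\bigl(\tfrac14+T^2;S\bigr)=(g-1)T^2+\frac{2T}\pi\sum_{\gamma\in\CS}\phi(T\ell_\gamma)
+O\Bigl(\frac{gT+\sum_{\gamma\in\CS}\log(4/\ell_\gamma)}{\log T}\Bigr).
\]
\end{lem}

\begin{proof}
Fix an even Schwartz function $\chi\ge0$ of integral one, whose Fourier transform is supported in $[-1,1]$. Let $\eta$ be a large multiple of $\chi*(1+|\cdot|)^{-4}$. Then $\eta(x)\asymp(1+|x|)^{-4}$ and $\eta(x)\ge\int_{|x|}^\infty\chi$. With $L=\log T$ and $I=(-T,T)$, set
\[
h_\pm(r)=\int_IL\chi\bigl(L(r-t)\bigr)\de t\pm\bigl(\eta(L(r-T))+\eta(L(r+T))\bigr).
\]
On the real line,
\[
h_-\le\mathbf 1_I\le h_+,\qquad|h_\pm(r)-\mathbf 1_I(r)|\ll\bigl(1+L\bigl||r|-T\bigr|\bigr)^{-4}.
\]
The transforms $\widehat h_\pm(u)=\frac1{2\pi}\int h_\pm(r)e^{-iru}\de r$ are supported in $[-L,L]$, and
\begin{equation}\label{eq:hhat}
\widehat h_\pm(u)=\frac{\sin Tu}{\pi u}+O(L^{-1})\qquad(u>0).
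\end{equation}
The functions $h_\pm$ are even and entire, and they decay like $|r|^{-4}$ in horizontal strips. They are therefore admissible in the Selberg trace formula. Writing $\lambda_j=\frac14+r_j^2$, it reads
\[
\sum_jh_\pm(r_j)=(g-1)\int_\R h_\pm(r)\,r\tanh(\pi r)\de r+\sum_\gamma\sum_{n\ge1}\frac{\ell_\gamma\,\widehat h_\pm(n\ell_\gamma)}{\sinh(n\ell_\gamma/2)},
\]
where $\gamma$ runs over unoriented primitive closed geodesics.

The integral equals $T^2+O(T/L)$. The imaginary $r_j$ contribute $O(ge^{L/2})$. For $\gamma\notin\CS$, a term with $n\ell_\gamma\le L$ is $O(e^{-n\ell_\gamma/2})$, so these terms also contribute $O(ge^{L/2})$ in total. Here $e^{L/2}=\sqrt T\ll T/L$.

For $\ell\le2\arsinh1$, splitting the sums at $n=1/\ell$ gives
\[
\sum_{n\ge1}\frac{\ell}{\sinh(n\ell/2)}\ll\log\frac4\ell,\qquad
\sum_{n\ge1}\frac1n\Bigl|\frac1{\sinh(n\ell/2)}-\frac2{n\ell}\Bigr|\ll1 .
\]
By \eqref{eq:hhat}, a geodesic in $\CS$ of length $\ell$ therefore contributes
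\[
\frac{2}{\pi\ell}\Cl(T\ell)+O\bigl(1+L^{-1}\log(4/\ell)\bigr).
\]
Using $h_-$ for the lower bound and $h_+$ for the upper bound proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}

We first describe $\phi$. The function $\Cl$ is $2\pi$-periodic, positive on $(0,\pi)$ and negative on $(\pi,2\pi)$. So $\phi$ can attain its minimum $-\beta$ only in $(\pi,2\pi)$. On that interval $\Cl''(x)=-\frac12\cot(x/2)>0$. Hence the nonnegative function $\Cl(x)+\beta x$ has a single zero $x_\star$, and it is a nondegenerate minimum. Moreover $\phi(x)\sim\log(1/x)$ as $x\to0$, and $\phi(x)\to0$ as $x\to\infty$. It follows that
\begin{equation}\label{eq:phi}
\phi(x)+\beta\gg\min\bigl(1,(x-x_\star)^2\bigr)+\log_+(1/x).
\end{equation}

Put $b=6\beta/\pi$, and define the nonnegative defect
\[
\CD(S,T)=\sum_{\gamma\in\CS}\bigl(\phi(T\ell_\gamma)+\beta\bigr)+\beta\,(3g-3-\#\CS).
\]
By \eqref{eq:phi}, $\sum_{\gamma\in\CS}\log(4/\ell_\gamma)\ll g\log T+\CD(S,T)$. Lemma \ref{lem:selberg} thus becomes
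\begin{equation}\label{eq:defect}
\frac{N(\frac14+T^2;S)}{g-1}=T^2-bT+O\Bigl(\frac T{\log T}\Bigr)+\Bigl(\frac{2T}\pi+O(1)\Bigr)\frac{\CD(S,T)}{g-1}.
\end{equation}

For the lower bound, define $T$ by $T^2=s^2+bs-C's/\log s$, where $C'$ is a large constant. Glue $2g-2$ pairs of pants whose boundary geodesics all have length $x_\star/T$. The resulting surface has $\CD(S,T)=0$. For large $s$, \eqref{eq:defect} gives $N(\frac14+T^2;S)\le(g-1)s^2=k$. Hence
\begin{equation}\label{eq:hyplower}
\lambda_k(S)\ge s^2+bs-C's/\log s .
\end{equation}

For the upper bound, let $S$ be any surface with $\lambda_k(S)=\frac14+T^2$ and $T\ge s$. The left-hand side of \eqref{eq:defect} is then at most $s^2$. This forces $T=s+O(1)$, and then
\begin{equation}\label{eq:hypupper}
\lambda_k(S)+\frac{s\,\CD(S,T)}{2(g-1)}\le s^2+bs+O\Bigl(\frac s{\log s}\Bigr).
\end{equation}
Together, \eqref{eq:hyplower} and \eqref{eq:hypupper} give the asymptotic formula for the supremum.

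For fixed $g$ and $k$, \eqref{eq:phi} and \eqref{eq:hypupper} bound the systole from below on the nonempty set $\{\lambda_k\ge\frac14+s^2\}$. By Mumford's compactness theorem and continuity of $\lambda_k$, the supremum is attained.

Finally, \eqref{eq:hyplower} and \eqref{eq:hypupper} show that a maximiser has $\CD(S,T)\ll g/\log s$. If $\log s\ge Cg$ with $C$ large, this forces $\#\CS=3g-3$, so $\CS$ is a pants decomposition. By \eqref{eq:phi}, each of its curves satisfies $|T\ell_\gamma-x_\star|\ll\sqrt{g/\log s}$. Since $T=s+O(1)$, the proof is complete. \qed

\end{document}
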